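\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Ass}{Assumption}

\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\newcommand\esp{\mathbb E}
\newcommand\pr{\mathbb P}
\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand\Tr{\mathrm{Tr}}
\newcommand\im{\mathrm{Im}\,}
\newcommand\SL{\mathrm{SL}_2(\R)}
\newcommand\TT{\mathfrak T}
\newcommand\step[1]{\medskip\noindent{\it #1}}

\title{Sparse weighted graphs with small degree: absolutely continuous spectrum and the quantum percolation threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
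\maketitle

\begin{center}
\begin{minipage}{14cm}
\begin{center}{\sc abstract:}\end{center}
For fixed $d$, the Erd\H os-R\'enyi graph $G(N,d/N)$ converges locally to the Poisson Galton-Watson tree of mean $d$. The adjacency operator of this tree is known to have absolutely continuous spectrum when $d$ is large, and the values $e$ and $1.42\ldots$ have been proposed for the threshold. We prove that absolutely continuous spectrum is present for every $d\geq 1.41$, so the threshold lies below both. When the edges carry i.i.d.\ weights with a small positive and a small negative moment, we prove that absolutely continuous spectrum persists at every disorder strength, for the limit of uniform $d$-regular graphs with $d\geq 3$ and for that of Erd\H os-R\'enyi graphs with $d>e$. The proofs rest on the mean sum
$$\TT_n(E)=\esp\sum_{|w|=n}|t_w(E)|$$
of the transmission coefficients from the root to generation $n$. In an explicit range of energies, $\TT_n\leq 2$ for all $n$, almost everywhere outside the absolutely continuous spectrum. We bound $\TT_n$ from below by a sum rule, and by a monomer-dimer identity at the centre of the band.
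\end{minipage}
\end{center}

\section{Introduction and statement of results}

We study adjacency matrices of weighted random graphs whose mean degree stays fixed as the number $N$ of vertices grows. When the degree diverges, Male and P\'ech\'e \cite{MP} obtained Wigner's law and asymptotic freeness for uniform regular weighted graphs. They also pointed out how little is understood when the degree is fixed. The limit is then a random operator on a tree, and the first question is whether it has absolutely continuous (a.c.) spectrum. This is the quantum percolation problem. The known results are perturbative, as they require a large degree or a weak disorder. Our purpose is to go beyond these regimes.

The model is the following. Let $G_N$ be the Erd\H os-R\'enyi graph $G(N,d/N)$ or the uniform $d$-regular graph $G_{N,d}$. Give i.i.d.\ real weights to its edges, and let $A_N$ be the weighted adjacency matrix. The local limit of $G_N$ is a unimodular Galton-Watson tree $(\mathcal U,o)$. In such a tree the degree of the root has a law $\pi$, with generating function $\varphi$, and the other vertices have independent numbers of children distributed as $K$, where
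$$\pr(K=k)=(k+1)\pi_{k+1}/\varphi'(1).$$
For $G(N,d/N)$ both laws are Poisson of mean $d$, and for $G_{N,d}$ one has $K=d-1$. We allow any $\pi$ and any weights subject to the next hypotheses.

\begin{Ass}\label{Ass}
\begin{enumerate}
\item The mean $m=\esp K$ satisfies $1<m<\infty$.
\item The weights are independent copies of a variable $\xi$, independent of the tree, and $\esp\big[|\xi|^{\eps}+|\xi|^{-\eps}\big]<\infty$ for some $\eps>0$.
\end{enumerate}
\end{Ass}

The law of $\xi$ need not have a density. The unweighted case is $\xi=1$. The weighted adjacency operator $A$ of $\mathcal U$ is almost surely essentially self-adjoint. If $\mu_o$ is its spectral measure at $o$, then $\esp\mu_o$ is the limit of the empirical spectral distribution of $A_N$, see \cite[Section 3]{Bor25}. As recalled in Section \ref{Sec:Main}, there is a deterministic Borel set $\Sigma\subset\R$ with the following property. Almost surely on the event that $\mathcal U$ is infinite, the density of the a.c.\ part of $\mu_o$ is positive a.e.\ on $\Sigma$ and zero a.e.\ off $\Sigma$. The question is thus whether the Lebesgue measure $|\Sigma|$ is positive.
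\\
\par Consider first the unweighted Erd\H os-R\'enyi graph. The mean measure $\esp\mu_o$ has a dense set of atoms, and it has a continuous part if and only if $d>1$ \cite{BSV}. Coste and Salez \cite{CS} proved that it has extended states at the single energy $0$ when $d>e$. Neither fact implies $|\Sigma|>0$. Keller \cite{Kel12} and Bordenave \cite{Bor15} obtained a.c.\ spectrum for Galton-Watson trees close to a regular tree. Arras and Bordenave \cite{AB} proved that $|\Sigma|>0$ for the Poisson tree when $d$ exceeds an unspecified large constant. In the opposite direction, Becker and Oltman \cite{BO} showed that slightly supercritical percolation on a regular tree has no a.c.\ spectrum.

Two candidates for the threshold of the Poisson tree are discussed in \cite{AB}. One is $e$, where the Karp-Sipser core appears \cite{KS,BGcore}. The other, close to $1.42$, is the prediction of Harris \cite{Har} and of Evangelou and Economou \cite{EE}. Its exact value $1.4215\ldots$, the root of $2d\log d=1$, is the point where the support of the kernel starts to percolate \cite{BGprl}. Our main result gives a.c.\ spectrum in the whole range covered by either prediction, and shows that neither value is the threshold.

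\begin{Th}[Quantum percolation]\label{Th:ER}
For the unweighted Poisson Galton-Watson tree of mean $d\geq 1.41$, one has $|\Sigma|>0$. Hence, almost surely on the event that the tree is infinite, its adjacency operator has a.c.\ spectrum.
\end{Th}

We turn to weighted graphs. On the regular tree, a.c.\ spectrum survives a small random potential \cite{Klein,ASW} and a small random perturbation of the weights \cite{KLW}. A strong random potential with a bounded density destroys it, see \cite{AW}. The case of strongly disordered weights is among the questions of \cite{Kel11}. We prove that weights never destroy it. The same holds for Erd\H os-R\'enyi graphs as soon as they have a core.

\begin{Th}[Arbitrary weights]\label{Th:Weights}
Let $\mathcal U$ be the $d$-regular tree with $d\geq3$, or the Poisson tree of mean $d>e$. For every law of the weights satisfying Assumption \ref{Ass}, one has $|\Sigma\cap(-\delta,\delta)|>0$ for all $\delta>0$.
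\end{Th}

For a general degree distribution we obtain a condition that involves one generation only.

\begin{Th}[An explicit condition]\label{Th:General}
Let $\xi_1,\xi_2,\dots$ be copies of $\xi$, independent of each other and of $K$. Under Assumption \ref{Ass}, one has $|\Sigma|>0$ provided that, for some $s>0$,
\begin{equation}\label{Eq:General}
\esp\bigg[\Big(\sum_{i=1}^K|\xi_i|\Big)\exp\Big(-\frac1{2s}\sum_{i=1}^K\xi_i^2\Big)\bigg]>\sqrt{\frac se}.
\end{equation}
In the unweighted case, this holds whenever $(\esp K)^3>\esp[K^2]$.
\end{Th}

For bond percolation on the $(k+1)$-regular tree, the last condition reads $m^2>m+1-p$ with $m=kp$. So there is a.c.\ spectrum for all $p\geq1.62\,p_c$, whatever $k\geq 2$.

These results have the following consequence for finite graphs.

\begin{Cor}[Eigenvectors]\label{Cor}
Let $G_N$ be a weighted Erd\H os-R\'enyi or uniform regular graph whose limit satisfies $|\Sigma|>0$. There is $\delta>0$ such that, for every $\eps>0$ and every choice of orthonormal eigenbases $(u_j)$ of $A_N$,
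$$\liminf_{N\to\infty}\ \esp\Big[\frac1N\sum_{j=1}^N\sum_{v=1}^N|u_j(v)|^2\,\one_{|u_j(v)|\leq\eps}\Big]\geq\delta.$$
\end{Cor}

We do not determine the threshold of the Poisson tree, and there is no reason to think that $1.41$ is optimal. Nor do we show that $\Sigma$ contains an interval. The next section describes the three statements on which the proofs are based.

\section{Main arguments: the transmission coefficients}\label{Sec:Main}

On a tree the signs of the weights are removed by a diagonal conjugation, so we assume $\xi>0$. Let $T$ be the weighted Galton-Watson tree in which every vertex, the root included, has offspring law $K$. The branches of $\mathcal U$ at $o$ are independent copies of $T$. For $v\in T$, we write $|v|$ for its generation, $T_v$ for the subtree formed by $v$ and its descendants, and $\xi_v$ for the weight of the edge from $v$ to its parent. Deleting finitely many edges preserves essential self-adjointness. For $z$ in the upper half-plane $\HH$, let $g_v(z)$ be the diagonal entry at $v$ of the resolvent of $T_v$, and let $g$ be its value at the root. Then
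\begin{equation}\label{Eq:Rec}
g_v(z)=-\Big(z+\sum_{u\text{ child of }v}\xi_u^2\,g_u(z)\Big)^{-1}.
\end{equation}
The Stieltjes transform $F$ of a probability measure has finite nonzero boundary values almost everywhere, and
\begin{equation}\label{Eq:Weak}
\big|\{E\in\R:|F(E+i0)|>t\}\big|\leq C/t
\end{equation}
with a universal constant $C$. By Fubini's theorem, for a.e.\ $E$ the limits $g_v(E)=g_v(E+i0)$ exist almost surely, satisfy \eqref{Eq:Rec}, and $\esp|g(E)|^{1/2}<\infty$. We only consider such energies, and set
$$\Sigma=\{E:\pr(\im g(E)>0)>0\}.$$
By \eqref{Eq:Rec}, $g_v(E)$ is real if and only if the values at all children of $v$ are real. So $\pr(\im g(E)=0)$ is a fixed point of the generating function of $K$, and it equals $1$ or the extinction probability. For $E\in\Sigma$, we deduce that $\im g(E)>0$ almost surely when $T$ is infinite. Formula \eqref{Eq:Rec} at the root of $\mathcal U$ now gives the property of $\Sigma$ announced in the introduction.

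Let $w$ be a vertex of generation $n\geq 1$, and let $v_0,\dots,v_n=w$ be the path from the root to $w$. Put $\xi_j=\xi_{v_j}$ and $W_j=z+\sum_u\xi_u^2g_u(z)$, where $u$ runs over the siblings of $v_j$. The transfer matrix of the path is
$$S_w(z)=M(\xi_1,W_1)\cdots M(\xi_n,W_n),\qquad M(\xi,W)=\begin{pmatrix}0&-1/\xi\\ \xi&W/\xi\end{pmatrix}.$$
It has determinant one and does not depend on $T_w$. The matrix $M(\xi,W)$ acts as the M\"obius map $x\mapsto-1/(W+\xi^2x)$, so \eqref{Eq:Rec} yields
\begin{equation}\label{Eq:Transfer}
S_w\binom{g_w}{1}=\frac{(-1)^n}{\prod_{j=1}^n\xi_j\,g_{v_{j-1}}}\binom g1,\qquad\text{and in particular}\quad g=S_w\cdot g_w .
\end{equation}
We define the transmission coefficient of the path, and its mean sum over a generation, by
$$t_w(z)=2\Big[(1,\,i)\,S_w(z)\binom i1\Big]^{-1},\qquad \TT_n(z)=\esp\sum_{|w|=n}|t_w(z)|.$$
When $\im W\geq0$, applying $M(\xi,W)$ to a vector $\binom XY$ does not decrease $\im(X\bar Y)$. It preserves this quantity when $W$ is real. Since $|X+iY|^2=|X|^2+|Y|^2+2\,\im(X\bar Y)\geq4\,\im(X\bar Y)$, we get
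\begin{equation}\label{Eq:t}
|t_w|\leq1\ \text{ on }\HH,\qquad\qquad |t_w|=\frac2{\|S_w\|+\|S_w\|^{-1}}\ \text{ when $S_w$ is real.}
\end{equation}
Finally, let $E_*=2\,(\operatorname{ess\,sup}\xi)\,(\operatorname{ess\,sup}K)^{1/2}\in(0,\infty]$.

\begin{Prop}\label{Prop:Crit}
For a.e.\ $E\in(-E_*,E_*)\setminus\Sigma$, one has $\TT_n(E)\leq2$ for all $n\geq1$.
\end{Prop}

This is proved in Section \ref{Sec:Crit}. That delocalization on a tree is governed by the sum of the moduli of the amplitudes, and not of their squares, goes back to Abou-Chacra, Anderson and Thouless \cite{AAT}. It was proved by Aizenman and Warzel \cite{AW} for potentials with a regular density, and used for L\'evy matrices in \cite{ABL}. Proposition \ref{Prop:Crit} is a version of their criterion which needs no density and can be tested at a single scale $n$.

We bound $\TT_n$ from below in two ways. The first is an average over the energy, in the spirit of the sum rules of Killip and Simon \cite{KiS}, see \cite{Den} for trees. Let $s>0$, and let $h$ be an even polynomial, nonnegative on $\R$, such that
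$$\omega(\mathrm dE)=\frac1{2\pi}\,h(E)\sqrt{4s-E^2}\ \one_{|E|\leq2\sqrt s}\ \mathrm dE$$
is a probability measure. Let $Q(x)=\sum_jq_jx^j$ be the even polynomial such that $Q'(z)$ is the polynomial part at infinity of $\frac12h(z)\sqrt{z^2-4s}$, and $q_0=\int\log|E|\,\omega(\mathrm dE)$. For $|w|=n$, consider the closed walks of length $j$ in $T\setminus T_w$ that visit at least one of $v_0,\dots,v_{n-1}$. Let $C_j(w)$ be the sum over these walks of the product of the weights, so that $C_0(w)=n$. We set $Q[w]=\sum_jq_jC_j(w)$.

\begin{Prop}\label{Prop:Sum}
Assume that $2\sqrt s\leq E_*$ and that
$$\sup_{n\geq1}\ \esp\sum_{|w|=n}\frac{\xi_1\cdots\xi_n}{1+\xi_n^2}\,e^{-Q[w]}=\infty .$$
Then $\big|\Sigma\cap[-2\sqrt s,2\sqrt s]\big|>0$.
\end{Prop}

The second way uses the imaginary axis, where \eqref{Eq:Rec} is the recursion of the monomer-dimer model \cite{HL}, as in \cite{BLS,CS}. Let $y$ be the unique solution in $(0,1)$ of $\varphi'(y)=(1-y)\varphi'(1)$.

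\begin{Prop}\label{Prop:Zero}
Assume that
\begin{equation}\label{Eq:Zero}
\esp\mu_o(\{0\})>2\varphi(y)+(1-y)\varphi'(y)-1.
\end{equation}
Then $|\Sigma\cap(-\delta,\delta)|>0$ for all $\delta>0$.
\end{Prop}

Propositions \ref{Prop:Sum} and \ref{Prop:Zero} are proved in Sections \ref{Sec:Sum} and \ref{Sec:Zero}. Theorem \ref{Th:ER} follows from Proposition \ref{Prop:Sum} with a polynomial $Q$ of degree ten, by a count carried out in Section \ref{Sec:ER}. The other results of the introduction can be deduced now.

\begin{proof}[Proof of Theorem \ref{Th:General}]
The function $s\mapsto s^{-1/2}e^{-u/2s}$ decreases for $s\geq u$, and $\sum_{i\leq K}\xi_i^2\leq E_*^2/4$. So we may assume that \eqref{Eq:General} holds for some $s\leq E_*^2/4$. Take the semicircular law $h=1/s$, for which $Q(x)=\frac12\log(s/e)+x^2/4s$. We have
$$C_2(w)\leq2\sum_{j=0}^{n-1}\ \sum_{u\text{ child of }v_j}\xi_u^2 .$$
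Let $\Theta>1$ be the ratio of the two sides of \eqref{Eq:General}. By the branching property, the expectation in Proposition \ref{Prop:Sum} is at least a positive constant times $\Theta^{n-1}$, which proves the first claim. If $\xi=1$, take $s=\esp[K^2]/m$. Jensen's inequality for the size-biased law of $K$ gives $\esp[Ke^{-K/2s}]\geq me^{-1/2}$. Thus \eqref{Eq:General} holds when $m^2>s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Weights}]
We check \eqref{Eq:Zero}, writing $x=1-y$. For the regular tree put $k=d-1\geq2$. Then $x=(1-x)^k$, and the right side of \eqref{Eq:Zero} equals $kx^2-(1-x)^2$. Bernoulli's inequality $(1+k^{-1/2})^k>1+\sqrt k$ says that $(1-t)^k<t$ at $t=1/(1+\sqrt k)$. Hence $x<1/(1+\sqrt k)$, and the right side is negative.

For the Poisson tree, $x=e^{-dx}$ and the right side equals $\Psi(x)$, where
$$\Psi(t)=(1+dt)e^{-dt}+\exp(-de^{-dt})-1.$$
One finds $\Psi'(x)=0$ and $\Psi''(x)=d^2x(d^2x^2-1)$, which is positive for $d>e$. Thus $\Psi(x)<\max_{[0,1]}\Psi$. Removing a leaf together with its neighbour preserves the dimension of the kernel, whatever the nonzero weights. Repeated on $G(N,d/N)$, this operation leaves $(\max_{[0,1]}\Psi+o(1))N$ isolated vertices in probability \cite{KS}, see also \cite{BLS}. By weak convergence of the spectral distribution, $\esp\mu_o(\{0\})\geq\max_{[0,1]}\Psi$.
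\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
The spectral measure of $A_N$ at a uniform vertex $v$ converges in law to $\mu_o$, by local convergence and essential self-adjointness. The sum $\sum_j|u_j(v)|^2\one_{|u_j(v)|>\eps}$ is at most the total mass of its atoms of size at least $\eps^2$. This total mass is upper semicontinuous for weak convergence. So one can take for $\delta$ the expected mass of the a.c.\ part of $\mu_o$.
\end{proof}

\section{Proof of Proposition \ref{Prop:Crit}}\label{Sec:Crit}

Fix $E\in(-E_*,E_*)\setminus\Sigma$, so that $g(E)$ is almost surely real. Choose $k\geq2$ with $\pr(K=k)>0$, and $b>0$ in a fixed countable dense subset of the support of $\xi$, such that $|E|<2b\sqrt k$. The M\"obius map
$$\phi(x)=-1/(E+kb^2x)$$
is elliptic, and we call $\zeta$ its fixed point in $\HH$. After discarding countably many energies, $\phi$ is conjugate to an irrational rotation of the circle $\R\cup\{\infty\}$.

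Let $K^*$ have the law $\pr(K^*=j)=(j+1)\pr(K=j+1)/m$. Let $W$ be the sum of $E$ and of $K^*$ independent copies of $\xi^2g(E)$, where $\xi$ and $g(E)$ are independent. Denote by $S_n\in\SL$ a product of $n$ independent copies of $M(\xi,W)$, with $\xi$ independent of $W$. By the branching property, for every measurable $f\geq0$,
\begin{equation}\label{Eq:Many}
\esp\sum_{|w|=n}f\big(S_w(E)\big)=m^n\,\esp f(S_n).
\end{equation}
In view of \eqref{Eq:t}, it is enough to prove that $m^n\,\esp\|S_n\|^{-1}\leq1$ for all $n$. We shall see that otherwise the transfer matrices drive a branching random walk in $\HH$ which survives locally, a notion studied in \cite{BP}.

\begin{Lem}\label{Lem:Return}
Let $B\subset\HH$ be a closed hyperbolic disc centred at $\zeta$, with interior $B^\circ\neq\emptyset$. If $m^n\,\esp\|S_n\|^{-1}>1$ for some $n$, there is $\ell\geq1$ such that
$$m^\ell\,\pr(S_\ell\cdot x\in B^\circ)\geq3\qquad\text{for all }x\in B.$$
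\end{Lem}

\begin{proof}[Proof of Proposition \ref{Prop:Crit}]
We admit Lemma \ref{Lem:Return} for the moment, and show that its conclusion is impossible. For $\eta>0$, put $q(\eta)=\pr\big(g(E+i\eta)\in B\big)$.

First, $q(\eta)>0$ for all small $\eta$. Indeed, the Green function at the root of the $k$-ary tree with constant weights $b$ tends to $\zeta$ at $E+i0$, so it lies in $B^\circ$ at $E+i\eta$ when $\eta$ is small. Fix such an $\eta$. By strong resolvent convergence, the same is true for every tree which is $k$-ary to a large enough depth, with weights close enough to $b$ up to that depth. This is an event of positive probability.

Next, work at $z=E+i\eta$. For $|w|=\ell$, consider the event that $g\in B$ and that $w$ is the only vertex of generation $\ell$ with $g_w\in B$. These events are disjoint. Moreover $g=S_w\cdot g_w$, and $g_w$ is independent of the tree outside $T_w$. Therefore
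$$q(\eta)\geq\int_BF_\eta(x)\,\pr\big(g(z)\in\mathrm dx\big),$$
where
$$F_\eta(x)=\esp\sum_{|w|=\ell}\one\Big\{S_w(z)\cdot x\in B,\ \ g_{w'}(z)\notin B\text{ for all }w'\neq w\text{ with }|w'|=\ell\Big\}.$$
Let $\eta_j\to0$ and $x_j\to x$ in $B$. Almost surely, each $g_{w'}(E+i\eta_j)$ tends to a real number, and $S_w(E+i\eta_j)$ tends to $S_w(E)$. Fatou's lemma and \eqref{Eq:Many} give
$$\liminf_jF_{\eta_j}(x_j)\geq m^\ell\,\pr(S_\ell\cdot x\in B^\circ)\geq3.$$
Since $B$ is compact, $\inf_BF_\eta\geq2$ for all small $\eta$. Then $q(\eta)\geq2q(\eta)$, which contradicts $q(\eta)>0$.
\end{proof}

To prove Lemma \ref{Lem:Return} we need the matrices $S_n$ to be spread out. The weights may be constant, so this regularity has to come from the branching.

\begin{Lem}\label{Lem:Haar}
The law of $S_6$ dominates a measure whose density with respect to the Haar measure of $\SL$ is continuous and everywhere positive.
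\end{Lem}

\begin{proof}[Proof of Lemma \ref{Lem:Return}]
The sequence $m^n\,\esp\|S_n\|^{-1}$ is supermultiplicative. So it is at least $\theta^n$, for some $\theta>1$, along an infinite sequence of $n$. The event $\|S_n\|>m^n$ contributes at most $1$. Splitting the remaining values of $\|S_n\|$ dyadically, we find for each such $n$ a number $R\geq1$ such that
\begin{equation}\label{Eq:Dyadic}
\frac{m^n}R\,\pr\big(R\leq\|S_n\|<2R\big)\geq\frac{\theta^n-1}{Cn}.
\end{equation}
Here and below, the constants $C,c,c'>0$ do not depend on $n$ or $R$.

Let $S,S'\in\SL$ have norms $r,r'\in[R,2R)$. Write $S=O_1\,\mathrm{diag}(r,1/r)\,O_2$ and $S'=O_3\,\mathrm{diag}(1/r',r')\,O_4$, where the $O_i$ are rotations. Suppose that $L=O_2L'O_3$ satisfies $\|L\|\leq2$ and $|L_{12}|\leq R^{-2}$. Then all the entries of $\mathrm{diag}(r,1/r)\,L\,\mathrm{diag}(1/r',r')$ have modulus at most $4$, and so $\|SL'S'\|\leq8$. The set of such $L'$ lies in a fixed compact set and has Haar measure at least $cR^{-2}$. By Lemma \ref{Lem:Haar},
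$$\pr\big(\|S_{2n+6}\|\leq8\big)\geq c'R^{-2}\,\pr\big(R\leq\|S_n\|<2R\big)^2.$$
The same lemma shows that $\pr(S_6\cdot x'\in B^\circ)$ is bounded below for $x'$ in the compact set $\{S\cdot x:\|S\|\leq8,\ x\in B\}$. With $\ell=2n+12$, we obtain from \eqref{Eq:Dyadic} that
$$\inf_{x\in B}m^\ell\,\pr(S_\ell\cdot x\in B^\circ)\geq c\Big(\frac{\theta^n-1}{Cn}\Big)^2.$$
This exceeds $3$ for $n$ large.
\end{proof}

The proof of Lemma \ref{Lem:Haar} relies on the following case of a theorem of Li, stated in \cite[Section 1]{Li} for general phases.

\begin{Th}[Li]\label{Th:Li}
Let $M$ be a random element of $\SL$ such that $\esp\|M\|^\alpha<\infty$ for some $\alpha>0$, and whose support generates a Zariski dense subgroup. Let $\nu$ be its stationary probability measure on $\R\cup\{\infty\}$. There is $\beta>0$ such that, for every $\chi\in C_c^\infty(\R)$,
$$\int e^{itx}\chi(x)\,\nu(\mathrm dx)=O(|t|^{-\beta})\qquad\text{as }|t|\to\infty.$$
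\end{Th}

\begin{proof}[Proof of Lemma \ref{Lem:Haar}]
Let $\nu$ be the law of $g(E)$ given that $T$ is infinite. Let $\mathcal E$ be the event that the root has exactly $k$ children, all with infinite subtrees. It has positive probability. Given $\mathcal E$,
\begin{equation}\label{Eq:Y}
g(E)=-1/Y,\qquad Y=E+\xi_1^2X_1+\dots+\xi_k^2X_k,
\end{equation}
where the $X_i$ have law $\nu$, the $\xi_i$ are copies of $\xi$, and all are independent.

\step{Step 1: the support.} By \eqref{Eq:Y}, if a real number $x$ is in the support of $\nu$, then so is $\phi(x)$. As $\nu(\{\infty\})=0$, the support of $\nu$ in the circle is mapped into itself by $\phi$. Since $\phi$ is an irrational rotation, the support is the whole circle.

\step{Step 2: Fourier decay.} Given that $T$ is infinite, single out the first child of the root with an infinite subtree. Then \eqref{Eq:Rec} reads $g(E)=M(\xi,W')\cdot X$, where $X$ has law $\nu$, and $\xi$, $W'$, $X$ are independent. So $\nu$ is stationary for $M(\xi,W')$. This matrix has a finite moment of small order, because of Assumption \ref{Ass} and the bound $\esp|g(E)|^{1/2}<\infty$. By Step 1 and the event $\mathcal E$, the support of $W'$ is $\R$. The products $M(b,u)^{-1}M(b,u')$ and $M(b,u)M(b,u')^{-1}$, for $u,u'\in\R$, give all upper and lower unipotent matrices, and these generate $\SL$. Hence Theorem \ref{Th:Li} applies to $\nu$.

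\step{Step 3: a density.} Say that $r\in\R$ is attained if $\nu$ dominates a nonzero, compactly supported positive measure in the Sobolev space $H^r(\R)$. The value $-1$ is attained. Suppose that $r$ is attained by a measure $\lambda$. Take $\chi\in C_c^\infty(\R)$ with $0\leq\chi\leq1$ and $\chi\neq0$. In \eqref{Eq:Y}, replace the law of $X_1$ by $\lambda$ and that of $X_2$ by $\chi\nu$, and restrict the weights to $[b/2,2b]$. For fixed weights, the resulting measure for $Y$ is a convolution. By Step 2 it is bounded in $H^{r+\beta}$, uniformly in the weights. Its average over the weights is therefore a nonzero measure in $H^{r+\beta}$. It has no atom, since $\chi\nu$ has none. Multiply it by a smooth cutoff with compact support in $\R\setminus\{0\}$, and push it forward by $Y\mapsto-1/Y$. Both operations preserve $H^{r+\beta}$, and a multiple of the result is dominated by $\nu$. So $r+\beta$ is attained. After finitely many steps, $\nu$ dominates a nonzero function $f\geq 0$ in $L^1\cap L^2$.

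If $Z\subset\R$ has positive measure, the function $u\mapsto\int_Zf(x-u)\,\mathrm dx$ is continuous and not identically zero. So the convolution of $f$, or of any dilate of $f$, with a measure of full support charges $Z$. By \eqref{Eq:Y} and Step 1, the law of $Y$ charges every set of positive Lebesgue measure. The same is then true of $\nu$. It is also true of the law of $W$, because $K^*=k-1\geq1$ with positive probability.

\step{Step 4: conclusion.} For fixed weights, a product of three matrices $M(\xi_i,W_i)$ equals a fixed matrix of $\SL$ times
$$\begin{pmatrix}1&c_1W_1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\c_2W_2&1\end{pmatrix}\begin{pmatrix}1&c_3W_3\\0&1\end{pmatrix},$$
with nonzero constants $c_i$. This expression is a diffeomorphism from $\{W_2\neq0\}$ onto the set of matrices whose lower left entry is nonzero. So the law of $S_3$ charges every set of positive Haar measure. It therefore dominates a bounded integrable density which is positive almost everywhere. The convolution square of this density is continuous and everywhere positive.
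\end{proof}

\section{Proof of Proposition \ref{Prop:Sum}}\label{Sec:Sum}

The proposition follows from an inequality which holds for each realization of the tree.

\begin{Lem}\label{Lem:Sum}
There is a constant $C$, depending only on $\omega$, such that for every $w$ with $|w|=n$,
$$\int\log|t_w(E)|\,\omega(\mathrm dE)\geq\log\frac{\xi_1\cdots\xi_n}{1+\xi_n^2}-Q[w]-C.$$
\end{Lem}

Indeed, suppose that $\Sigma\cap[-2\sqrt s,2\sqrt s]$ is negligible. Proposition \ref{Prop:Crit}, Jensen's inequality and Lemma \ref{Lem:Sum} give
$$2\geq\int\TT_n\,\mathrm d\omega\geq\esp\sum_{|w|=n}\exp\Big(\int\log|t_w|\,\mathrm d\omega\Big)\geq e^{-C}\,\esp\sum_{|w|=n}\frac{\xi_1\cdots\xi_n}{1+\xi_n^2}\,e^{-Q[w]}$$
for all $n$, contrary to the hypothesis.

\begin{proof}[Proof of Lemma \ref{Lem:Sum}]
Write $S=S_w$ and $T'=T\setminus T_w$. For $j<n$, let $g_j'$ be the analogue of $g_{v_j}$ in the tree $T'$.

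\step{Step 1: reduction to Green functions.} By definition,
$$2/t_w=S_{22}\,\big(1+iS_{21}/S_{22}\big)\,\big(S\cdot i+i\big).$$
Multiplying on the right by $M(\xi,W)$ changes the ratio $r=-S_{21}/S_{22}$ into $-\xi^2/(W+r)$. By induction, $-\xi_n^{-2}S_{21}/S_{22}$ is the Stieltjes transform of a probability measure. So is $S\cdot i$, since it maps $\HH$ into $\HH$ and is equivalent to $-1/z$ as $z\to i\infty$. For any such transform $F$, \eqref{Eq:Weak} bounds $\int\log(1+|F|)\,\mathrm d\omega$ by a constant, because $\omega$ has a bounded density. Moreover, \eqref{Eq:Transfer} with $g_w$ replaced by $0$ gives $|S_{22}|^{-1}=\prod_{j=1}^n\xi_j|g'_{j-1}|$. It thus remains to prove that
\begin{equation}\label{Eq:SumRule}
-\sum_{j=0}^{n-1}\int\log|g_j'(E)|\,\omega(\mathrm dE)\leq Q[w].
\end{equation}

\step{Step 2: finite trees.} Let $U(x)=\int\log|x-E|\,\omega(\mathrm dE)$. For $z$ outside the support of $\omega$,
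$$\int\frac{\omega(\mathrm dE)}{z-E}=Q'(z)-\frac12h(z)\sqrt{z^2-4s},$$
since both sides have the same jump across the support and vanish at infinity. Hence $Q-U$ is even, vanishes on $[-2\sqrt s,2\sqrt s]$, and has derivative $\frac12h(x)\sqrt{x^2-4s}\geq0$ for $x>2\sqrt s$.

Assume that $T'$ is finite. Let $A'$ be its adjacency matrix, and $A''$ the principal submatrix obtained by deleting $v_0,\dots,v_{n-1}$. Cramer's rule gives
$$\prod_{j=0}^{n-1}|g_j'(E)|=\frac{|\det(E-A'')|}{|\det(E-A')|}.$$
So the left side of \eqref{Eq:SumRule} equals $\Tr\,U(A')-\Tr\,U(A'')$. By Cauchy's interlacing theorem and the monotonicity of $Q-U$, we have $\Tr\,(Q-U)(A'')\leq\Tr\,(Q-U)(A')$. The left side of \eqref{Eq:SumRule} is therefore at most $\Tr\,Q(A')-\Tr\,Q(A'')=Q[w]$.

\step{Step 3: infinite trees.} Truncate $T'$ at depth $R$. For $R$ large this does not change $Q[w]$. As $R\to\infty$, the truncated Green functions converge to $g_j'$ at every point of $\HH$, by essential self-adjointness. Their logarithms have imaginary part in $(0,\pi)$ and converge at $i$. So these logarithms are bounded in the Hardy space $H^2$ of $\HH$ for the measure $\mathrm dE/(1+E^2)$, and their boundary values converge weakly in $L^2(\mathrm dE/(1+E^2))$ to those of $\log g_j'$. Since $\omega$ has a bounded density with compact support, \eqref{Eq:SumRule} passes to the limit.
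\end{proof}

\section{Proof of Proposition \ref{Prop:Zero}}\label{Sec:Zero}

Suppose that $|\Sigma\cap(-\delta,\delta)|=0$ for some $0<\delta<E_*$. Each $t_w$ is analytic and bounded by $1$ on $\HH$, so $|t_w(i\eta)|$ is at most the Poisson integral of its boundary values. By Proposition \ref{Prop:Crit}, $\TT_n(i\eta)\leq2+m^n\eta/\delta$. Hence
\begin{equation}\label{Eq:Upper}
\limsup_{\eta\to0}\TT_n(i\eta)\leq2\qquad\text{for all }n.
\end{equation}
We shall contradict this. We use the mass transport principle on $\mathcal U$, which is preserved by local weak limits \cite{AL}.

\step{Step 1: the imaginary axis.} Let $u,v$ be neighbours in $\mathcal U$. Delete the edge $uv$, and write $i\gamma_{v\to u}$ for the diagonal entry at $v$ of the resolvent at $i\eta$ of the component of $v$. Since trees are bipartite, $\gamma_{v\to u}>0$. We call it the message from $v$ to $u$. By \eqref{Eq:Rec},
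\begin{equation}\label{Eq:Dimer}
\gamma_{v\to u}=\Big(\eta+\sum_{w\sim v,\,w\neq u}\xi_{vw}^2\gamma_{w\to v}\Big)^{-1}.
\end{equation}
Put $Y_u=\eta+\sum_{v\sim u}\xi_{uv}^2\gamma_{v\to u}$ and $x_{uv}=\xi_{uv}^2\gamma_{v\to u}/Y_u$. Since $Y_u=\xi_{uv}^2\gamma_{v\to u}+1/\gamma_{u\to v}$, we have
$$x_{uv}=\frac{\xi_{uv}^2\gamma_{u\to v}\gamma_{v\to u}}{1+\xi_{uv}^2\gamma_{u\to v}\gamma_{v\to u}}=x_{vu}.$$
Moreover $1-\sum_vx_{ov}=\eta/Y_o$, which tends to $\mu_o(\{0\})$ as $\eta\to0$.

Now consider a path $v_0,\dots,v_n=w$ in a branch of $\mathcal U$, and let $\gamma_j$ be the message from $v_j$ to its parent. With $D=\mathrm{diag}(i,1)$, each matrix $-iD^{-1}M(\xi_j,W_j)D$ has nonnegative entries. Their product $\tilde S$ has entries summing to $2/|t_w(i\eta)|$. By \eqref{Eq:Transfer},
$$\tilde S\binom{\gamma_n}1=\frac1\Pi\binom{\gamma_0}1,\qquad\Pi=\prod_{j=1}^n\xi_j\gamma_{j-1}.$$
So the sum of the entries is at most $(1+\gamma_0)(1+1/\gamma_n)/\Pi$. Setting $p_j=\xi_j^2\gamma_{j-1}\gamma_j$, we have $\Pi^2=p_1\cdots p_n\,\gamma_0/\gamma_n$, and thus
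\begin{equation}\label{Eq:Lower}
|t_w(i\eta)|\geq2\,(p_1\cdots p_n)^{1/2}\,\vartheta(\gamma_0)\,\vartheta(\gamma_n),\qquad\vartheta(\gamma)=\frac{\sqrt\gamma}{1+\gamma}.
\end{equation}

\step{Step 2: a nondegenerate limit.} Take a sequence $\eta\to0$ along which the weighted tree, marked by the $\gamma_{v\to u}\in[0,\infty]$ and the $x_{uv}\in[0,1]$, converges locally in law. We keep the same notation for the limit. It is unimodular and satisfies \eqref{Eq:Dimer} with $\eta=0$, where $1/0=\infty$. The messages entering a ball around the root are i.i.d.\ and independent of that weighted ball. We also have $\esp[1-\sum_vx_{ov}]=\esp\mu_o(\{0\})$. If $Y_u>0$, then $\sum_vx_{uv}=1$. If $Y_u=\infty$, then $x_{uv}=0$ unless $\gamma_{v\to u}=\infty$. If $0<Y_u<\infty$, the formula defining $x_{uv}$ remains valid.

We claim that a message lies in $(0,\infty)$ with positive probability. Suppose not. By \eqref{Eq:Dimer}, the probability that a message vanishes solves the equation defining $y$, so it equals $y$. Let $V_0$ be the set of vertices receiving no infinite message, and $V_2$ the set of those receiving at least two. If $u\in V_2$ and $x_{uv}>0$, then $\gamma_{v\to u}=\infty$ and $\gamma_{u\to v}=0$, which forces $v\in V_0$. Let each $u\in V_2$ send the mass $x_{uv}$ to its neighbour $v$. The total mass sent by $u$ is $1$, so
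$$\esp\Big[\one_{o\in V_0}\sum_vx_{ov}\Big]\geq\pr(o\in V_2).$$
As $\sum_vx_{ov}=1$ when $o\notin V_0$, we obtain
$$\esp\mu_o(\{0\})\leq\pr(o\in V_0)-\pr(o\in V_2)=\varphi(y)-\big(1-\varphi(y)-(1-y)\varphi'(y)\big).$$
This contradicts \eqref{Eq:Zero} and proves the claim.

\step{Step 3: a stationary path.} Call an edge open if its two messages lie in $(0,\infty)$. On an open edge, $0<x_{uv}<1$. If $uv$ is open, then $0<Y_v<\infty$, and every edge $vw$ with $x_{vw}>0$ is open. By Step 2, and since $\pr(K\geq2)>0$, with positive probability $o$ is joined by an open edge to a vertex having at least three open edges.

Define a non-backtracking walk on open edges. Having moved from $u$ to $v$, it goes to $w\neq u$ with probability
$$\frac{x_{vw}}{1-x_{uv}}=\x\!_{\phantom{.}}$$
\vspace{-2.2em}
$$\phantom{\frac{x_{vw}}{1-x_{uv}}=}\ \xi_{vw}^2\,\gamma_{v\to u}\,\gamma_{w\to v}.$$
Along the walk, these probabilities are the numbers $p_j$ of Step 1. The weights $x_{uv}(1-x_{uv})$ are invariant, because
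$$\sum_{u\sim v,\,u\neq w}x_{uv}(1-x_{uv})\,\frac{x_{vw}}{1-x_{uv}}=x_{vw}(1-x_{vw}).$$
Let $\widehat\pr$ be the law of the marked tree and the walk, when the first edge $(o,v_0)$ is an open edge weighted by $x_{ov_0}(1-x_{ov_0})$. Its normalizing constant $Z$ lies in $(0,1]$. By mass transport, the marked tree seen from the current edge of the walk is stationary under $\widehat\pr$. In particular, $(p_j)$ is a stationary sequence in $(0,1]$, and the $\gamma_j$ have a common law on $(0,\infty)$. We have $\widehat\pr(p_1<1)>0$. By Poincar\'e's recurrence theorem, $p_1\cdots p_n\to0$ almost surely on the event $\{p_1<1\}$. Together with the tightness of $\gamma_n$ in $(0,\infty)$, this gives
\begin{equation}\label{Eq:Diverge}
\widehat\esp\Big[(p_1\cdots p_n)^{-1/2}\,\vartheta(\gamma_0)\,\vartheta(\gamma_n)\Big]\underset{n\to\infty}\longrightarrow\infty .
\end{equation}
On the other hand, sum \eqref{Eq:Lower} over the neighbours $v_0$ of $o$ and over the paths of length $n$ in their branches. Then let $\eta\to0$ along our sequence, keeping only the paths that are open in the limit. By Fatou's lemma and the bound $x_{ov_0}(1-x_{ov_0})\leq1$,
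$$\varphi'(1)\,\liminf\TT_n(i\eta)\geq2Z\ \widehat\esp\Big[(p_1\cdots p_n)^{-1/2}\,\vartheta(\gamma_0)\,\vartheta(\gamma_n)\Big].$$
In view of \eqref{Eq:Diverge}, this contradicts \eqref{Eq:Upper} for $n$ large.\qed

\section{Proof of Theorem \ref{Th:ER}}\label{Sec:ER}

For the Poisson tree, the condition $(\esp K)^3>\esp[K^2]$ of Theorem \ref{Th:General} reads $d^2>d+1$. It holds for $d\geq1.62$. So we may assume that $1.41\leq d\leq1.62$, and we apply Proposition \ref{Prop:Sum}. Here $E_*=\infty$ and $\xi=1$.

\step{Step 1: the choice of $\omega$.} Take $h(x)=x^4(4s-x^2)^2/(6s^5)$. Then $\omega$ is the probability measure under which $E$ is symmetric and $E^2/4s$ has the Beta$(5/2,7/2)$ law. This gives $q_0=\frac12\log s+\frac{23}{120}$. From the expansion $(1-4u)^{5/2}=1-10u+30u^2-20u^3-10u^4+O(u^5)$, we get
\begin{equation}\label{Eq:Q}
Q(x)=\frac12\log s+\frac{23}{120}-\frac{5x^2}{12s}-\frac{5x^4}{12s^2}+\frac{5x^6}{12s^3}-\frac{5x^8}{48s^4}+\frac{x^{10}}{120s^5}.
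\end{equation}

\step{Step 2: a change of measure.} By the branching property,
$$\esp\sum_{|w|=n}e^{-Q[w]}=d^n\,\esp\, e^{-Q[\mathrm{path}]}.$$
On the right, $T\setminus T_w$ is replaced by a path of $n$ vertices, each of which is the root of an independent Poisson tree of mean $d$. We favour paths with thin surroundings. For $a>0$, let $\tilde\pr$ be the law under which, in these side trees, the roots and their children have Poisson offspring of mean $a$, while all later generations keep the mean $d$. The relative entropy of $\tilde\pr$ with respect to $\pr$ is $n(1+a)\big(a\log(a/d)-a+d\big)$. By Jensen's inequality,
\begin{equation}\label{Eq:Tilt}
\log\esp\sum_{|w|=n}e^{-Q[w]}\geq nf(d)-\tilde\esp\, Q[\mathrm{path}],\qquad f(d)=\log d-(1+a)\Big(a\log\frac ad-a+d\Big).
\end{equation}

\step{Step 3: closed walks.} As for the moments of the Erd\H os-R\'enyi graph \cite{BGmom}, we sort the closed walks according to the tree $F$ that they cover. Let $\kappa_j(F)$ be the number of closed walks of length $j$ in $F$ that use every edge, divided by the number of automorphisms of $F$.

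An embedding of $F$ that meets the path does so along a segment. Let $x,y\in F$ be the vertices sent to the left and right ends of this segment, possibly equal. By the formula for the factorial moments of a Poisson variable, the mean number of embeddings of $F$ that meet the path is $nN_F+O(1)$, where
$$N_F=\sum_{x,y\in F}\ \prod_{u\in F}\lambda_{\mathrm{dist}(u,[x,y])},\qquad\lambda_0=1,\quad\lambda_1=\lambda_2=a,\quad\lambda_r=d\ \text{ for }r\geq3.$$
Thus $\tilde\esp\, C_j=nc_j+O(1)$ for $j\geq2$, with $c_j=\sum_F\kappa_j(F)N_F$.

There are thirteen trees with one to five edges. In the table, $(l_1,\dots,l_r)$ stands for $r$ paths of lengths $l_1,\dots,l_r$ glued at a common end. The tree $H$ has two adjacent vertices of degree three and four leaves. Blank entries are zero.

\begin{center}\small
\begin{tabular}{l|rrrrr|l}
$F$&$\kappa_2$&$\kappa_4$&$\kappa_6$&$\kappa_8$&$\kappa_{10}$&$N_F$\\ \hline
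$(1)$&1&1&1&1&1&$2+2a$\\
$(2)$&&2&6&14&30&$2+4a+3a^2$\\
$(3)$&&&3&16&60&$2+4a+6a^2+2a^3+2a^2d$\\
$(1,1,1)$&&&2&12&50&$6a+6a^2+4a^3$\\
$(4)$&&&&4&30&$2+4a+6a^2+4a^3+a^4+(4a^2+2a^3)d+2a^2d^2$\\
$(1,1,2)$&&&&8&70&$4a+8a^2+8a^3+2a^4+2a^3d+a^2d^2$\\
$(1,1,1,1)$&&&&2&20&$12a^2+8a^3+5a^4$\\
$(5)$&&&&&5&$2+4a+6a^2+4a^3+2a^4+(4a^2+4a^3+2a^4)d$\\
&&&&&&$\quad+\,(4a^2+2a^3)d^2+2a^2d^3$\\
$(1,1,3)$&&&&&10&$4a+6a^2+8a^3+4a^4+a^5+(2a^2+4a^3+a^4)d$\\
&&&&&&$\quad+\,(2a^2+3a^3)d^2+a^2d^3$\\
$(1,2,2)$&&&&&10&$2a+8a^2+10a^3+6a^4+a^5+(4a^3+2a^4)d$\\
&&&&&&$\quad+\,a^3d^2+2a^2d^3$\\
$H$&&&&&5&$8a^2+12a^3+10a^4+2a^5+4a^3d^2$\\
$(1,1,1,2)$&&&&&10&$6a^2+14a^3+10a^4+2a^5+3a^4d+a^2d^3$\\
$(1,1,1,1,1)$&&&&&2&$20a^3+10a^4+6a^5$
\end{tabular}
\end{center}
Summing over $F$, we obtain
\begin{align*}
c_2&=2+2a,\qquad c_4=6+10a+6a^2,\qquad c_6=20+50a+48a^2+14a^3+6a^2d,\\
c_8&=70+242a+322a^2+176a^3+30a^4+(48a^2+24a^3)d+16a^2d^2,\\
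c_{10}&=252+1142a+2000a^2+1600a^3+550a^4+62a^5\\
&\qquad+(280a^2+300a^3+70a^4)d+(170a^2+70a^3)d^2+50a^2d^3.
\end{align*}
By \eqref{Eq:Tilt} and Proposition \ref{Prop:Sum}, it is enough to find $a$ and $s$ such that
$$f(d)>\mathcal Q(d):=q_0+q_2c_2+q_4c_4+q_6c_6+q_8c_8+q_{10}c_{10}.$$

\step{Step 4: conclusion.} Take $a=6/5$ and $s=11/5$. We have the exact values
\begin{align*}
c_2&=4.4,\qquad c_4=26.64,\qquad c_6=173.312+8.64\,d,\\
c_8&=1190.416+110.592\,d+23.04\,d^2,\\
c_{10}&=8561.95584+1066.752\,d+365.76\,d^2+72\,d^3.
\end{align*}
Inserting them in \eqref{Eq:Q} gives, with an error less than $10^{-6}$ in each coefficient,
$$\mathcal Q(d)=0.332070+0.018814\,d-0.043309\,d^2+0.011642\,d^3.$$
The derivative of $\mathcal Q$ is convex, and it is less than $-0.02$ at $1.41$ and at $1.62$. So $\mathcal Q$ decreases on $[1.41,1.62]$. The function
$$f(d)=3.64\log d-2.2\,d+2.64\,(1-\log1.2)$$
increases on that interval, since $3.64/1.62>2.2$. Finally,
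$$\mathcal Q(1.41)<0.3052<0.3073<f(1.41).$$
Hence $f>\mathcal Q$ on $[1.41,1.62]$, and Theorem \ref{Th:ER} is proved.\qed

\end{document}
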